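\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\KK}{\mathcal K}
\newcommand{\JJ}{\mathcal J}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\Ree}{\operatorname{Re}}

\begin{document}

\title{Jacobians and anti-pluricanonical curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which rational surface automorphisms of positive entropy have an anti-pluricanonical curve on an equivariant blowdown. They are exactly those whose normalized Jacobians at saddle cycles take finitely many absolute values. In particular, the question of Gizatullin, Harbourne and McMullen, whose answer is negative in general, has a positive answer for every automorphism preserving a volume form or an absolutely continuous measure of positive entropy. The main tool is an algebraization theorem for holomorphic data on stable and unstable manifolds. It also gives a Liv\v sic theorem for rational cocycles.
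\end{abstract}
\subjclass{14J26; 14J50, 37F80, 32H50}
\keywords{automorphism, anti-pluricanonical curve, saddle point, algebraization}
\maketitle

\section{Introduction}

We work over $\C$. The following question goes back to Gizatullin, Harbourne \cite{Ha} and McMullen \cite[\S 12]{Mc}. We state it for a single automorphism.

\begin{question}\label{Q}
Let $g$ be an automorphism of a smooth projective rational surface $X$, acting with infinite order on $\mathrm{Pic}(X)$. When is there a $g$-equivariant smooth blowdown $X\to Y$ with $|-mK_Y|\ne\emptyset$ for some $m\ge1$?
\end{question}

The members of $|-mK_Y|$ are the \emph{anti-pluricanonical curves}. Zhang \cite[Theorems 1.2 and 1.7]{Zh} showed that such a blowdown exists when $g$ has null entropy, and when $g$ has a periodic curve of positive arithmetic genus. Bedford and Kim \cite{BK} found automorphisms of positive entropy for which it does not exist; see also Lesieutre \cite{Le}. Our main result tells the two kinds of automorphisms apart by their dynamics.

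An \emph{eigenform} of $g$ is a nonzero rational section $\Omega$ of some $K_X^{\otimes m}$, $m\ge1$, with $g^*\Omega=\delta\Omega$ for some $\delta\in\C^*$. A point $x=g^n(x)$ is a \emph{saddle} if $D_xg^n$ has one eigenvalue of modulus $<1$ and one of modulus $>1$. Set
$$\JJ(g):=\{\,|\det D_xg^n|^{1/n} \mid x=g^n(x)\text{ is a saddle},\ n\ge1\}.$$

\begin{theorem}\label{ThA}
Let $g$ be an automorphism of positive entropy of a smooth projective rational surface $X$. The following are equivalent.
\begin{itemize}
\item[(1)] Some $g$-equivariant smooth blowdown of $X$ has an anti-pluricanonical curve.
\item[(2)] $g$ has an eigenform.
\item[(3)] $\JJ(g)$ is finite.
\item[(4)] The closure of $\JJ(g)$ contains no interval.
\end{itemize}
\end{theorem}

The substance is in (4) $\Rightarrow$ (2). The same proof settles Question \ref{Q} for conservative automorphisms.

\begin{theorem}\label{ThB}
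Let $X,g$ be as in Theorem $\ref{ThA}$. Suppose that $g$ preserves either
\begin{itemize}
\item[(1)] a continuous positive volume form on the complement of its periodic curves; or
\item[(2)] a probability measure of positive entropy which is absolutely continuous with respect to Lebesgue measure.
\end{itemize}
Then $g$ has an eigenform with $|\delta|=1$, and some $g$-equivariant smooth blowdown of $X$ has an anti-pluricanonical curve.
\end{theorem}

\begin{remark}
(1) A non-rational compact complex surface with an automorphism of positive entropy is bimeromorphic to a torus, a K3 surface or an Enriques surface (see \cite{Ca2}). So on any compact complex surface, an automorphism of positive entropy which is conservative in either sense preserves a volume form $|\Omega|^{2/m}$ with $\Omega$ meromorphic.

(2) The examples without invariant curves in \cite{BK} and \cite{Le} preserve no continuous volume form and no absolutely continuous probability measure of positive entropy.

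(3) The set $\JJ(g)$ is an invariant of $C^1$ conjugacy. Hence so is condition (1) of Theorem \ref{ThA}.
\end{remark}

The next theorem is our means of passing from periodic points to algebraic geometry. We write $\P(E)$ for the bundle of lines in $E$.

\begin{theorem}\label{ThC}
Let $g$ be an automorphism of positive entropy of a smooth projective surface $X$. Then some iterate $h$ of $g$ has a saddle fixed point $p$ with the following property. Let $E$ be an $h$-linearized algebraic vector bundle on $X$. Let $\ell^s$ and $\ell^u$ be $h$-invariant holomorphic sections of $\P(E)$ along the immersed curves $W^s(p)$ and $W^u(p)$. If they agree at all transverse homoclinic points, then they are the restrictions of one $h$-invariant rational section of $\P(E)$.
\end{theorem}

The field-theoretic form of this result, Theorem \ref{field}, also gives:

\begin{theorem}\label{ThD}
Let $X,g$ be as in Theorem $\ref{ThC}$, let $Z\subset X$ be a curve, and let $A:X\setminus Z\to \mathrm{GL}_r(\C)$ be a morphism. Suppose that $A(g^{n-1}x)\cdots A(gx)A(x)=I$ for every saddle $x=g^n(x)$ whose orbit misses $Z$. Then $A=(B\circ g)B^{-1}$ for a rational map $B:X\dashrightarrow \mathrm{GL}_r(\C)$.
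\end{theorem}

\begin{setup}{\bf Earlier work.}
The closest rigidity theorem is due to Cantat and Dupont \cite{CDp}: if the measure of maximal entropy is absolutely continuous, then $g$ comes from a torus. In Theorem \ref{ThB} the measure need not have maximal entropy. In one variable, rigidity theorems are deduced from homoclinic orbits by Ji and Xie \cite{JX}.

We borrow several ideas. Matching solutions at homoclinic points is standard in the theory begun by Liv\v sic \cite{Li}. The count in Lemma \ref{grid} follows Bedford, Lyubich and Smillie \cite{BLS2}. The proof of Theorem \ref{field} is a dimension count in the manner of Siegel, using the balanced norms of \cite{BLY}. Lemma \ref{journe} adapts Journ\'e's argument \cite{Jo}; see \cite{NT} for Cantor sets. Slices contained in real lines are studied for H\'enon maps in \cite{CDj}. The vanishing of invariant tensors is a familiar device for Anosov systems \cite{BFL}.
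\end{setup}

\section{Conventions and preliminary results}

\begin{setup}{\bf Conventions.}
Throughout, $g$ is an automorphism of a smooth projective surface $X$, of entropy $\log\lambda>0$. There are nef $\R$-divisors $L^\pm\not\equiv0$ with $g^*L^\pm\equiv\lambda^{\pm1}L^\pm$. The sum $L=L^++L^-$ satisfies $L^2>0$ and $L.K_X=0$. An irreducible curve $C$ is periodic if and only if $L.C=0$. There are finitely many such curves and their intersection matrix is negative definite; see \cite[\S 2]{Zh}. We denote their union by $D$. The iterates of any other irreducible curve have unbounded degree.
\end{setup}

\begin{lemma}\label{eigen}
The following hold.
\begin{itemize}
\item[(1)] If an iterate of $g$ has an eigenform, so does $g$. If $Y\dashrightarrow X$ is a dominant equivariant map of surfaces and $g_Y$ has an eigenform, so does $g$.
\item[(2)] Let $X$ be rational. Then $g$ has an eigenform if and only if $K_X$ is in the $\Q$-span of the components of $D$, if and only if Theorem $\ref{ThA}(1)$ holds.
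\item[(3)] $D$ contains finitely many saddles. If $g$ has an eigenform, then $|\det D_xg^n|^{1/n}=|\delta|^{1/m}$ at all other saddles.
\item[(4)] If $g$ preserves a rational section of $\P(T_X)$ or of $\P(S^2T_X)$, then it has an eigenform.
\end{itemize}
\end{lemma}

\begin{proof}
(1) If $\Omega$ is an eigenform of $g^k$, take $\prod_{i=0}^{k-1}(g^i)^*\Omega$. Next let $\omega\neq0$ be a rational $2$-form on $X$ and $e$ the degree of $Y$ over $X$. If $h\omega^m$ is an eigenform on $Y$, take $\mathrm{Norm}(h)\,\omega^{me}$.

(2) The divisor of an eigenform is invariant, so it is supported on $D$. Conversely, suppose $mK_X\sim Z$ with $Z$ supported on $D$. Then $Z$ is unique by negative definiteness, hence invariant, and it is the divisor of an eigenform.

An anti-pluricanonical curve has $L$-degree zero, so it gives an eigenform. Conversely, given an eigenform, blow down equivariantly until $D$ contains no $(-1)$-curve. Write its divisor as $Z^+-Z^-$, with $Z^\pm\ge0$ having no common component. Then $0\le mK_X.Z^+\le (Z^+)^2$, so $Z^+=0$.

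(3) An invariant germ of curve at a saddle is its stable or unstable manifold. So a saddle on $D$ gives an attracting or repelling periodic point on the normalization of a component, and each normalization has at most two. Off $D$, an eigenform has no zero or pole, whence $(\det D_xg^n)^m=\delta^n$.

(4) After passing to $g^2$ or to an equivariant double cover, we have an invariant singular holomorphic foliation. By Cantat and Favre \cite[Th\'eor\`eme 3.1]{CF} (see also \cite{CDp}), an automorphism of positive entropy of a projective surface with such a foliation is a Kummer example. In particular it is equivariantly dominated by an automorphism of a torus. Apply (1).
\end{proof}

\begin{setup}\label{box}{\bf Pesin boxes.}
Each class $L^\pm$ contains a unique closed positive current $T^\pm$. These currents have H\"older potentials. After scaling, $\mu=T^+\wedge T^-$ is a mixing hyperbolic probability measure; see \cite{Ca2}.

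In a coordinate bidisc $\B=\{|x|<1,|y|<1\}$, call a holomorphic graph $y=\gamma(x)$ over the unit disc \emph{horizontal} if $|\gamma|$ and $|\gamma'|$ are at most a fixed small constant $\le 1/10$. Define \emph{vertical} graphs symmetrically. A horizontal and a vertical graph meet at exactly one point, and do so transversally.

Given a curve $Z\supseteq D$, there are such a bidisc, relatively compact in $X\setminus Z$, and a compact set $P\subset\B$ with $\mu(P)>0$, having the following properties.
\begin{itemize}
\item[(a)] The local stable and unstable manifolds of the points of $P$ form a horizontal and a vertical lamination, with intersection $P$. There are measures $m^s,m^u$ on the sets of leaves such that $\mu|_P=m^s\otimes m^u$ and
$$S^+:=\int[W]\,dm^s(W)\le T^+,\qquad S^-:=\int[V]\,dm^u(V)\le T^-.$$
\item[(b)] Let $n$ be large, $z\in P\cap g^{-n}P$, and $V$ a vertical graph. Then $g^nW^s_\loc(z)\subset W^s_\loc(g^nz)$, and $g^nV$ contains a vertical graph through $g^n(V\cap W^s_\loc(z))$. Its distance from $W^u_\loc(g^nz)$ tends to $0$ uniformly as $n\to\infty$. The symmetric statement holds for $g^{-1}$.
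\item[(c)] For every large $n$ there is a saddle $p=g^n(p)$ in $\B$ whose orbit misses $Z$, with $W^s_\loc(p)$ horizontal and $W^u_\loc(p)$ vertical.
\end{itemize}
Property (a) is the product structure of \cite{BLS1}, established for projective surfaces in \cite{Ca1} and \cite{Du}; see also \cite{CDp}. Properties (b) and (c) are Pesin theory together with mixing, as in \cite[\S 2]{BLS2}. The Lyapunov charts can be taken disjoint from $Z$ because $\log\dist(\cdot,Z)$ is $\mu$-integrable.
\end{setup}

\begin{setup}\label{ass}{\bf Assumption.}
We fix $p$ as in \ref{box}(c) and replace $g$ by an iterate fixing $p$. Let $\alpha,\beta$ be the eigenvalues at $p$, with $|\alpha|<1<|\beta|$. Parametrize $W^s(p)$ and $W^u(p)$ by injective immersions $\xi^s,\xi^u:\C\to X$ with
$$g\,\xi^s(\zeta)=\xi^s(\alpha\zeta),\qquad g\,\xi^u(\zeta)=\xi^u(\beta\zeta).$$
Both curves are Zariski dense since $p\notin D$. Let $H\ni p$ be the set of their transverse intersection points. Put $H^s=(\xi^s)^{-1}(H)$ and $H^u=(\xi^u)^{-1}(H)$.

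Define $\rho$ by $|\alpha|^{-\rho}=\lambda$ on the stable side and by $|\beta|^\rho=\lambda$ on the unstable side. A meromorphic function on $\C$ is \emph{tame} if its Nevanlinna characteristic is $O(r^\rho)$. A subset of $\C$ is \emph{sparse} if it has $O(r^\rho)$ points in $|\zeta|\le r$. The zeros and poles of a nonzero tame function are sparse.
\end{setup}

\begin{lemma}\label{tame}
Rational functions on $X$ pull back to tame functions under $\xi^s$ and $\xi^u$. If $E$ is a $g$-linearized vector bundle and $\ell$ is an invariant holomorphic section of $\P(E)$ along $\xi^s$ or $\xi^u$, then the ratios of the coordinates of $\ell$ in a rational frame are tame.
\end{lemma}

\begin{proof}
We treat $\xi=\xi^u$. Choose smooth forms $\omega_i$ giving a basis of $H^{1,1}(X,\R)$, with $\omega_1$ K\"ahler. Iterating $g^*\omega_i=\sum c_{ij}\omega_j+dd^cv_i$ gives $(g^n)^*\omega_1=\sum_j c_{j,n}\omega_j+dd^cu_n$, with $c_{j,n}$ and $\sup|u_n|$ of size $O(\lambda^n)$. Integrating against a cut-off function shows that $\xi(|\zeta|<|\beta|^n)$ has area $O(\lambda^n)$. So $\xi$ has characteristic $O(r^\rho)$, which gives the first claim.

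Let $e$ be a nowhere zero section of $\ell$. Then $g\cdot e(\zeta)=c(\zeta)e(\beta\zeta)$. Multiplying $e$ by $\prod_{j\ge1}c(\beta^{-j}\zeta)/c(0)$ makes $c$ constant, and then $\log\|e(\zeta)\|=O(\log|\zeta|)$. The homogeneous coordinates of $\ell$ are $\sigma_i(e)$, where the $\sigma_i$ are sections of an ample twist of $E^*$. The first main theorem of Nevanlinna theory gives the second claim.
\end{proof}

\begin{lemma}\label{grid}
There are $C,\kappa>0$ and, for all large $n$, a finite family $\mathcal V_n$ of disjoint vertical graphs in $\xi^u(|\zeta|<C|\beta|^n)$, with weights of total sum $1$, such that:
\begin{itemize}
\item[(1)] each weight is at most $C\lambda^{-n}$;
\item[(2)] for every $\eta>0$ and $n\ge n_0(\eta)$, the graphs passing within $\eta$ of any given point of $\frac12\B$ have total weight at most $C\eta^\kappa$.
\end{itemize}
There is a similar family $\mathcal W_n$ of horizontal graphs in $\xi^s(|\zeta|<C|\alpha|^{-n})$.
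\end{lemma}

\begin{proof}
For $z\in P\cap g^{-n}P$, let $V(z)\subset g^nW^u_\loc(p)$ be the graph given by \ref{box}(b). Two such graphs are equal or disjoint since $\xi^u$ is injective. Weight them by the image of the normalized restriction of $\mu$ to $P\cap g^{-n}P$. The normalizing factor is bounded, by mixing.

Fix $V\in\mathcal V_n$ and put $V'=V\cap\frac12\B$. The slice $T^+\wedge[V']$ has bounded mass, so $T^+\wedge[g^{-n}V']$ has mass $O(\lambda^{-n})$. If $V(z)=V$, then $W^s_\loc(z)$ meets $g^{-n}V'$. By \ref{box}(a), these leaves have $m^s$-measure $O(\lambda^{-n})$. This gives (1).

The leaves of $S^-$ passing within $2\eta$ of a point meet the horizontal line through it in a disc of radius $4\eta$. The slice of $T^-$ gives mass $O(\eta^\kappa)$ to this disc, because the potentials are H\"older. Now (2) follows from \ref{box}(a) and (b).
\end{proof}

The points $W\cap V$, with $W\in\mathcal W_n$ and $V\in\mathcal V_n$, are distinct points of $H$. We call them the \emph{grid points} and give them the product weights. Each has weight $O(\lambda^{-2n})$. Hence:
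\begin{equation}\label{sparse}
\text{the grid points with parameter in a sparse set have weight }O(\lambda^{-n}).
\end{equation}

\section{Algebraization; proofs of Theorems \ref{ThC} and \ref{ThD}}

Let $\KK$ be the set of pairs $(f^s,f^u)$ of tame functions with the following property: there are sparse sets $\Sigma^s,\Sigma^u$ such that
$$f^s(a)=f^u(b)\quad\text{whenever}\quad \xi^s(a)=\xi^u(b)\in H,\ a\notin\Sigma^s,\ b\notin\Sigma^u.$$
By \eqref{sparse}, if one member of a pair vanishes identically then so does the other. So $\KK$ is a field. It contains $\C(X)$, and the action of $g$ extends to it by $(f^s,f^u)\mapsto(f^s(\alpha\,\cdot),f^u(\beta\,\cdot))$.

\begin{theorem}\label{field}
The following hold.
\begin{itemize}
\item[(1)] $\KK$ is algebraic over $\C(X)$.
\item[(2)] Every $g$-stable finitely generated extension of $\C(X)$ in $\KK$ equals $\C(X)$.
\end{itemize}
\end{theorem}

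\begin{proof}
(1) Suppose that $f_1,f_2,f_3\in\KK$ are algebraically independent. We take $d$ large, and then $n$ large in terms of $d$. Constants are independent of $d$ and $n$. Put
$$M=\tbinom{d+3}{3},\qquad \eta=d^{-3/\kappa},\qquad N=\lceil d^{1.1}\rceil,\qquad N'=\lceil d^{1.2}\rceil .$$
On each side, write $(1:f_1:f_2:f_3)$ with entire functions having no common zero. Their monomials of degree $d$ give maps $\Phi^s,\Phi^u:\C\to\C^M\setminus\{0\}$, and the image of each spans $\C^M$. By \eqref{sparse}, outside an exceptional set of weight $o(1)$, the two maps send a grid point to the same point of $\P^{M-1}$. Let $\pi$ be the normalized image of the weights of the non-exceptional points. We shall show that $\pi$ concentrates near a subspace of dimension $\le NN'$, for a norm in which it is evenly spread.

\smallskip
\emph{Step 1: the norm.} Let $\Phi$ be either map, and let $l\neq0$ be a linear form. By Jensen's formula, $l\circ\Phi$ has at most $Cd\lambda^n$ zeros in the disc of Lemma \ref{grid}. This is uniform in $l$, because the mean of $\log|l\circ\Phi|$ on the unit circle is bounded below for $\|l\|=1$. So every hyperplane has $\pi$-measure $O(d\lambda^{-n})<1/(2M)$.

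For $T\in \mathrm{SL}_M(\C)$ we have $\|Tv\|\ge\|T\|^{1-M}\|v\|$, and also $\|Tv\|\ge \|T\|\,|l(v)|$ for some unit form $l$. By compactness there is $c_n>0$ such that $\{|l(v)|<c_n\|v\|\}$ has measure $<1/(2M)$ for all unit $l$. Hence
$$\int\log\frac{\|Tv\|}{\|v\|}\,d\pi\ \ge\ \tfrac12\log\|T\|+\log \min(c_n,1),$$
and the integral attains its minimum. From now on we use the Hermitian norm given by a minimizer. The critical point equation says that for every subspace $S$, with orthogonal projection $\mathrm{pr}_S$,
\begin{equation}\label{bal}
\int\frac{\|\mathrm{pr}_Sv\|^2}{\|v\|^2}\,d\pi=\frac{\dim S}{M}.
\end{equation}

\smallskip
\emph{Step 2: good points.} The Riesz measure $\sigma$ of $\log\|\Phi\|$ is the average of the zero divisors of the $l\circ\Phi$, over unit forms $l$. So it has mass $\le Cd\lambda^n$ on the same disc. By Lemma \ref{grid}(1), the weighted mean of $\sigma(\Gamma)$ over the graphs $\Gamma$ of either family is $O(d)$. Call $\Gamma$ \emph{good} if $\sigma(\Gamma)\le C_1d$, with $C_1$ so large that the good graphs of each family have weight $\ge0.99$.

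Parametrize a good graph by its coordinate $t$, $|t|<1$. Its grid points lie in $|t|\le1/10$. By the Riesz decomposition, we can multiply $\Phi$ by a nowhere zero holomorphic function to get $\Phi_\Gamma$ with
$$\log\|\Phi_\Gamma(t)\|=\int\log\Bigl|\frac{t-s}{1-\bar st}\Bigr|\,d\sigma(s)\le0 .$$
Averaging over $|t|=1/10$ gives a point $t_0$ on that circle with $\|\Phi_\Gamma(t_0)\|\ge e^{-Cd}$. Choose a unit form $l$ with $|l\Phi_\Gamma(t_0)|=\|\Phi_\Gamma(t_0)\|$. The function $l\Phi_\Gamma$ has $O(d)$ zeros in $|t|<3/4$. Divide them out and apply Harnack's inequality. We get
\begin{equation}\label{low}
\|\Phi_\Gamma(t)\|\ge\varepsilon:=d^{-C_2d}
\end{equation}
for $|t|\le1/10$ outside $O(d)$ discs of radius $\eta$.

Call a grid point $W\cap V$ \emph{good} if it is non-exceptional, both graphs are good, and \eqref{low} holds at it for both. By Lemma \ref{grid}(2), the excluded discs cost weight $O(d\eta^\kappa)$. So the good points have weight $\ge0.97$.

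\smallskip
\emph{Step 3: the subspace.} Choose $V\in\mathcal V_n$ and $W_1,\dots,W_N\in\mathcal W_n$ independently at random, according to the weights. With probability $\ge0.94$, at least half of the points $W_i\cap V$ are good. The probability that two of them have parameters on $V$ within $\eta$ of each other is $O(N^2\eta^\kappa)=O(d^{-0.8})$. So we can fix $W_1,\dots,W_N$ such that a set of $V$ of weight $\ge0.9$ has the following property: $k=\lceil N/2\rceil$ of the points $W_i\cap V$ are good, with $\eta$-separated parameters $t_1,\dots,t_k$.

Let $S\subset\C^M$ be spanned by the first $N'$ Taylor coefficients at $0$ of the $\Phi_{W_i}$, for the good $W_i$. Then $\dim S\le NN'$. Let $\mathrm{pr}$ be the projection to $S^\perp$. By the Schwarz lemma, $\|\mathrm{pr}\,\Phi_{W_i}\|\le10^{-N'}$ at grid points. At a good point the vectors $\Phi_V$ and $\Phi_{W_i}$ are proportional. So for $V$ as above,
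$$\|\mathrm{pr}\,\Phi_V(t_j)\|\le10^{-N'}/\varepsilon\qquad(1\le j\le k).$$
Since $\|\Phi_V\|\le1$, Lagrange interpolation with Hermite's remainder gives
$$\|\mathrm{pr}\,\Phi_V(t)\|\le k\,\eta^{-k}\,10^{-N'}/\varepsilon+2(2/9)^k\qquad(|t|\le1/10).$$
The right side is $\le\varepsilon/2$, because $d\log d=o(N)$ and $N\log d=o(N')$. Thus $\|\mathrm{pr}_S\Phi_V\|^2\ge\frac34\|\Phi_V\|^2$ at every good point of $V$. These points have total weight $\ge0.87$. By \eqref{bal}, $\dim S\ge M/2$. This contradicts $\dim S=O(d^{2.3})$, and (1) is proved.

\smallskip
(2) By (1), the extension has finite degree $e$. Let $Y$ be the minimal resolution of the normalization of $X$ in it. Then $g$ lifts to an automorphism $g_Y$, and $\xi^s,\xi^u$ lift equivariantly to maps $\tilde\xi^s,\tilde\xi^u:\C\to Y$. The branch curve is invariant, so $Y\to X$ is \'etale over $X\setminus D$. Thus $\B$ is covered by $e$ disjoint sheets.

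The Green currents of $g_Y$ are the pull-backs of $T^\pm$. Hence the normalized pull-back of $\mu$ is mixing for $g_Y$. For $z\in P\cap g^{-n}P$, let $\tilde z$ be its lift to the sheet containing $\tilde\xi^u(0)$. By \ref{box}(b), $\tilde\xi^u$ lifts $V(z)$ to the sheet containing $g_Y^n(\tilde z)$. By mixing, each sheet receives a set of vertical graphs of weight $1/e+o(1)$. The same holds for horizontal graphs. So the two lifts of a grid point coincide with probability $1/e+o(1)$.

On the other hand, a primitive element of the extension separates the points of the fibres over the complement of a curve in $X$. It belongs to $\KK$, so by \eqref{sparse} the two lifts coincide with probability $1-o(1)$. Hence $e=1$.
\end{proof}

\begin{setup}{\bf Proof of Theorem \ref{ThC}.}
Take $p$ as in \ref{ass}. In a general rational frame of $E$, the affine coordinates of $(\ell^s,\ell^u)$ belong to $\KK$, by Lemma \ref{tame}. By invariance they generate a $g$-stable extension of $\C(X)$. By Theorem \ref{field} they are rational. The resulting section is invariant since $W^s(p)$ is Zariski dense. \qed
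\end{setup}

An equivariant algebraic affine bundle is the complement of a hyperplane subbundle in some $\P(E)$ with $E$ linearized. So Theorem \ref{ThC} applies to affine bundles as well.

\begin{setup}{\bf Proof of Theorem \ref{ThD}.}
Here $g$ is the original automorphism. Take $p=g^k(p)$ as in \ref{box}(c), with orbit missing $Z\cup D$, and apply \ref{ass} to $g^k$. Put $A_k=(A\circ g^{k-1})\cdots A$. It is regular near $p$, and $A_k(p)=I$. Define meromorphic matrices by
\begin{align*}
B^u(\zeta)&=A_k(\xi^u(\beta^{-1}\zeta))\,A_k(\xi^u(\beta^{-2}\zeta))\cdots,\\
B^s(\zeta)^{-1}&=\cdots A_k(\xi^s(\alpha\zeta))\,A_k(\xi^s(\zeta)).
\end{align*}
We have $B^u(\beta\zeta)=A_k(\xi^u(\zeta))B^u(\zeta)$. So the characteristic of $(1:B^u)$ satisfies $T(|\beta|r)\le T(r)+O(r^\rho)$, and the entries of $B^u$ are tame. The same holds for $B^s$.

The points of $W^s(p)$ whose forward orbit meets $Z$ have sparse parameters, as one sees by summing a geometric series. So do the points of $W^u(p)$ whose backward orbit meets $Z$. At any other $q\in H$, the matrix $(B^s)^{-1}B^u$ is the product of $A_k$ along the whole $g^k$-orbit of $q$. This is the limit of the products along the saddle cycles which shadow long segments of that orbit, so it is $I$.

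By Theorem \ref{field}, there is a rational $B$ with $A_k=(B\circ g^k)B^{-1}$. Then $G=(B\circ g)^{-1}AB$ is $g^k$-invariant. It is constant because there are only finitely many periodic curves. Applying \ref{box}(c) to a larger curve gives $G^n=I$ for all large $n$. So $G=I$. \qed
\end{setup}

\section{Constant Jacobian and invariant connections}

We keep Assumption \ref{ass}. By a \emph{horseshoe} we mean a transitive locally maximal hyperbolic set containing $p$. Every finite subset of $H$ lies in a horseshoe. The main result of this section is:

\begin{theorem}\label{conn}
Suppose there is $c>0$ such that $|\det D_xg^n|^2=c^n$ for every periodic point $x=g^n(x)$ of every horseshoe. Then $g$ has an eigenform, or preserves a rational connection on $K_X$, or preserves a rational projective connection on $X$.
\end{theorem}

\begin{setup}\label{prep}
We begin with some preparation. Fix a smooth volume form and write $g^*\vol=c\,e^{\varphi}\vol$. On each horseshoe, Liv\v sic's theorem \cite{Li} gives a H\"older solution of $f\circ g-f=\varphi$ with $f(p)=0$. On $H$ it is given by
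\begin{equation}\label{f}
f=-\sum_{n\ge0}\varphi\circ g^n=\sum_{n\ge1}\varphi\circ g^{-n},
\end{equation}
independently of the horseshoe.

Choose coordinates $z=(x,y)$ at $p$ with $\xi^s(x)=(x,0)$ and $\xi^u(y)=(0,y)$. Then
$$g(x,y)=\bigl(\alpha x(1+O(y)),\ \beta y(1+O(x))\bigr).$$
Let $\Lambda$ be a horseshoe. For points $(a,0)$ and $(0,b)$ of $\Lambda\cap H$ near $p$, let $V_a$ be the local unstable manifold of the first and $W_b$ the local stable manifold of the second. They are graphs over a fixed disc:
\begin{equation}\label{leaves}
V_a:\ x=a(1+O(y)),\qquad W_b:\ y=b(1+O(x)),
\end{equation}
with constants depending only on $\Lambda$. Indeed, this is clear for $|a|$ bounded below. It persists under iteration, because $x$ is multiplied by factors $\alpha(1+O(y_j))$ with $\sum|y_j|=O(|y|)$. By the local product structure, $\Lambda\cap H$ consists near $p$ of the points $V_a\cap W_b$.
\end{setup}

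\begin{lemma}\label{line}
Each of $H^s$ and $H^u$ is either Zariski dense in $\C=\R^2$ or contained in a real line through $0$.
\end{lemma}

\begin{proof}
Suppose that a nonzero real polynomial vanishes on $H^s$. Since $\alpha H^s=H^s$ and $|\alpha|\neq1$, its homogeneous parts vanish there too. So $H^s$ lies in finitely many lines through $0$.

Take $a,a'\in H^s\setminus\{0\}$, $b\in H^u\setminus\{0\}$, and a horseshoe containing the corresponding points. We may replace $b$ by $\beta^{-j}b$, so that it is as small as we like. As $i\to\infty$, the points $V_{\alpha^ia}\cap W_b$ and $V_{\alpha^ia'}\cap W_b$ tend to $(0,b)$ along one smooth real curve in $W_b\subset W^s(p)$. By \eqref{leaves}, $\arg(a/a')=O(|b|)$ modulo $\pi$. Hence $a/a'\in\R$.
\end{proof}

When $H^s$ or $H^u$ lies in a line, we rescale so that the line is $\R$. The corresponding eigenvalue is then real.

\begin{lemma}\label{journe}
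Suppose that $H^u$ is Zariski dense. Put $(t,F)=(x,f)$ if $H^s$ is Zariski dense, and $(t,F)=(\Ree x,\Imm x)$ if $H^s\subset\R$. For each $k$ there are a real polynomial $R(t,y)$ and a finite subset of $H$ such that, for every horseshoe $\Lambda$ containing this subset:
\begin{itemize}
\item[(1)] $F-R=O(|z|^k)$ on $\Lambda\cap H$ near $p$.
\item[(2)] Suppose $H^s$ is Zariski dense, $q\in\Lambda\cap H$ and $j\le k$. Then a $C^j$ function which is $o(\dist(\cdot,q)^j)$ on $\Lambda\cap H$ has zero $j$-jet at $q$.
\end{itemize}
\end{lemma}

\begin{proof}
We regard $t$ and $y$ as real vectors. Choose finite sets $A_0\subset H^s$ and $B_0\subset H^u$ on which interpolation by real polynomials of degree $\le k$, in $t$ and in $y$ respectively, is uniquely solvable. Let $\Lambda$ contain the corresponding points.

(1) We first check the following. On $\Lambda\cap H\cap V_a$, both $t$ and $F$ are restrictions of smooth functions of $y$, with $C^{k+1}$ norms $O(|a|)$ and $O(1)$. On $\Lambda\cap H\cap W_b$, both $y$ and $F$ are restrictions of smooth functions of $t$, with $C^{k+1}$ norms $O(|b|)$ and $O(1)$.

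For $F=f$ this follows from \eqref{f}, \eqref{leaves} and Cauchy's estimates. For $F=\Imm x$ only $W_b$ needs attention. The parameter $\zeta$ of $W^s(p)$ is a univalent function of $x$ on $W_b$. It is real on $H$, in particular at $x=0$. By Koebe's theorem, its real locus in a fixed small disc is a uniformly smooth arc. By \eqref{leaves}, the tangent of this arc at $0$ makes an angle $O(|b|)$ with $\R$. So the arc is a uniformly smooth graph over $t$, as required.

For small $r$ choose $i,j$ with $|\alpha|^i\asymp|\beta|^{-j}\asymp r$, and put
$$G_r=\{V_a\cap W_b\mid a\in\alpha^iA_0,\ b\in\beta^{-j}B_0\}.$$
After rescaling, $G_r$ tends to $A_0\times B_0$. So there is a unique polynomial $R_r$, of degree $\le k$ in $t$ and $\le k$ in $y$, equal to $F$ on $G_r$. Moreover, a polynomial of this kind which is $O(\epsilon)$ on $G_r$ has coefficients $O(\epsilon r^{-m})$ in total degree $m$. Let $\|\cdot\|_r$ be the largest modulus of a coefficient, where those of total degree $m$ are multiplied by $r^{\max(0,\,m-k-1/2)}$. Put $M_r=1+\|R_r\|_r$.

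Let $|a|=O(r)$. Along $V_a$, a monomial not involving $t$ has zero derivatives of order $k+1$. Any other monomial, of total degree $m$, has derivatives $O(r^{\max(1,\,m-k)})$. So $F-R_r$ has derivatives of order $k+1$ of size $O(M_r)$ along $V_a$. The same holds along $W_b$ for $|b|=O(r)$.

We now use Taylor's formula twice, within distance $O(r)$ of $p$. On the vertical leaves of $G_r$, the function $F-R_r$ vanishes on an interpolation set, so it is $O(M_rr^{k+1})$. Any $W_b$ with $|b|=O(r)$ meets these leaves in an interpolation set, so the same bound holds on it. Thus
\begin{equation}\label{approx}
F-R_r=O(M_rr^{k+1})\quad\text{on }\Lambda\cap H\cap\{|z|=O(r)\}.
\end{equation}
Apply this on $G_{r/2}$. The coefficients of $R_{r/2}-R_r$ in degree $m$ are $O(M_rr^{k+1-m})$. Hence $M_{r/2}\le(1+Cr^{1/2})M_r$, and $M_r$ is bounded along $r=2^{-n}$. The coefficients of degree $m\le k$ then converge, with error $O(r^{k+1-m})$. The terms of higher degree are $O(r^{k+1/2})$ for $|z|=O(r)$. Let $R$ be the limit of the part of degree $\le k$. It depends only on the sets $G_r$, and \eqref{approx} gives (1).

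(2) It suffices to find in $\Lambda\cap H$, at every small scale about $q$, a set close to a product of similar copies of $A_0$ and $B_0$. The lowest homogeneous Taylor term cannot be small on such sets unless it is zero. For $q=p$ use $G_r$. Otherwise apply \eqref{leaves} at $g^{-N}q$ and $g^Nq$ with $N$ large, and transport back by the holomorphic maps $g^{\pm N}$. This gives approximate copies of $A_0$ in $W^s_\loc(q)$ and of $B_0$ in $W^u_\loc(q)$, at every small scale. The invariant manifolds through these points intersect in the required set, since their tangents vary continuously on $\Lambda$.
\end{proof}

\begin{setup}{\bf Proof of Theorem \ref{conn}.}
By Lemma \ref{line} there are three cases.

\smallskip
\emph{Case 1: $H^s\subset\R$ and $H^u\subset\R$.} Let $(\bar X,\bar g)$ be the complex conjugate pair. For $\xi=\xi^s,\xi^u$ put $\bar\xi(\zeta)=\overline{\xi(\bar\zeta)}$. The homoclinic parameters are real, so pull-back by $(\bar\xi^s,\bar\xi^u)$ embeds $\C(\bar X)$ in $\KK$. The image is $g$-stable because $\alpha,\beta\in\R$. By Theorem \ref{field}, there is a dominant equivariant rational map $\iota:X\dashrightarrow\bar X$ with $\iota\circ\xi=\bar\xi$.

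As in Lemma \ref{tame}, choose nowhere zero sections $e^s,e^u$ of $K_X$ along $\xi^s,\xi^u$, equal at $p$, with $g^*e=\alpha\beta\,e$. Equation \eqref{f} says that $|e^s|=|e^u|$ on $H$. So the two sections $e(\zeta)\otimes\overline{e(\bar\zeta)}$ of $K_X\boxtimes K_{\bar X}$ agree at homoclinic points. Their coefficients in a rational frame are tame, by the proof of Lemma \ref{tame}. By Theorem \ref{field} they come from a rational section of $K_X\otimes\iota^*K_{\bar X}$, which $g^*$ multiplies by a constant. Its image in $K_X^{\otimes2}$ under pull-back of forms is an eigenform.

\smallskip
\emph{Case 2: exactly one of the two sets lies in $\R$.} Replacing $g$ by $g^{-1}$ if necessary, we may assume it is $H^s$. For small $a\in H^s$, let $m(a)$ be the slope $dx/dy$ of $W^u(p)$ at $(a,0)$. Invariance gives
\begin{equation}\label{slope}
m(\alpha a)=c_1(a)m(a)+c_2(a),
\end{equation}
with $c_1,c_2$ holomorphic and $c_1(0)=\alpha/\beta$. Choose $l$ with $|\alpha|^l<|\alpha/\beta|$, and take $R$ from Lemma \ref{journe} with $k=2l$. Since $F=0$ on $H^s\times\{0\}$, we can write
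$$R(t,y)=\Imm(m_0(t)y)+O(|y|^2+|t|^{2l})$$
with $m_0$ a complex polynomial.

Fix $a\ne0$ in $H^s$ and let $t=\alpha^ia$. Evaluate $F-R$ at $V_t\cap W_{\beta^{-j}b}$, where $|\beta|^{-j}\asymp|t|^l$, for two $\R$-independent $b\in H^u$. At these points $\Imm x=\Imm(m(t)y)+O(|y|^2)$. We obtain $m(t)-m_0(t)=O(|t|^l)$. So $m_0$ solves \eqref{slope} modulo $t^l$.

On a small disc, the map $u\mapsto(u(\alpha\,\cdot)-c_2)/c_1$ is a contraction of the space of holomorphic functions $m_0+O(t^l)$. Let $\tilde m$ be its fixed point. At $\alpha^ia$ the difference $m-\tilde m$ is $O(|\alpha|^{li})$. By \eqref{slope} it is either zero or of size $\asymp|\alpha/\beta|^i$. So it is zero.

Thus $\tilde m$ defines an invariant holomorphic line field along $W^s(p)$ which is tangent to $W^u(p)$ on $H$. Along $W^u(p)$ take the tangent line field. Theorem \ref{ThC} and Lemma \ref{eigen}(4) give an eigenform.

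\smallskip
\emph{Case 3: both sets are Zariski dense.} Take $k$ large in terms of $\alpha,\beta$, and an even $K$ much larger than $k$.

\emph{An invariant volume form near $p$.} Let $R$ be given by Lemma \ref{journe} for the exponent $K$. By part (2) of that lemma, $R\circ g-R-\varphi$ vanishes to order $K$ at $p$. By Taylor's formula it equals $e_1+e_2$ near $p$, where $e_1=O(|x|^{K/2})$ and $e_2=O(|y|^{K/2})$ are smooth with small support. Put
$$U=R+\sum_{n\ge0}e_1\circ g^n-\sum_{n\ge1}e_2\circ g^{-n},$$
where each sum stops when the orbit leaves a fixed small bidisc. The sums converge in $C^k$ near $p$. We have $U\circ g-U=\varphi$ and $U-R=O(|z|^{K/2})$. So $\nu=e^{-U}\vol$ satisfies $g^*\nu=c\,\nu$ near $p$. This equation transports $\nu$ to germs $\nu^s$ along $W^s(p)$ and germs $\nu^u$ along $W^u(p)$.

We claim that $\nu^s$ and $\nu^u$ have the same $k$-jet at each $q\in H$. Choose $\Lambda\ni q$ as in Lemma \ref{journe}. On $\Lambda\cap H$, the function $f-U$ is $O(|z|^{K/2})$, and it is constant along orbit segments near $p$. The segment through $(x,y)$ comes within $O(\min(|x|,|y|)^{\epsilon})$ of $p$, where $\epsilon>0$ depends only on $\alpha,\beta$. Hence $f-U=O(\min(|x|,|y|)^{k+1})$ there. So both germs at $q$ agree with $e^{-f}\vol$ on $\Lambda\cap H$, up to $O(\dist(\cdot,q)^{k+1})$. Lemma \ref{journe}(2) proves the claim.

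\emph{A vanishing principle.} Let $\tau$ be a tensor of rank $\le5$ built naturally from the $5$-jet of $\nu$, and unchanged when $\nu$ is multiplied by a constant. It is $g$-invariant and is defined along both curves. By the claim, its two values at a point of $H$ agree. We assert:
\begin{equation}\label{van}
\text{if }\tau(p)=0,\text{ then }\tau=0\text{ along }W^s(p)\text{ and }W^u(p).
\end{equation}
Indeed, for $q\in H$ we have $(g^n)_*\tau(q)\to0$ both as $n\to+\infty$ and as $n\to-\infty$. Decompose $\tau(q)$ using the two tangent lines at $q$ and their conjugates. The image of a nonzero component has norm $\asymp(|\alpha|^i|\beta|^j)^n$, with the same $i,j$ in both directions of time. So $\tau(q)=0$. Now $\tau(x,0)$ vanishes on the sets $\alpha^iA_0$, so it is $o(|x|^{k-5})$. Invariance gives $\|\tau(x,0)\|\le C^n\|\tau(\alpha^nx,0)\|$ with $C$ independent of $k$. As $k$ is large, $\tau(x,0)=0$. The unstable side is symmetric.

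\emph{The curvature.} Write $\nu=\varrho\,|dx\wedge dy|^2$ and $\theta=\partial\bar\partial\log\varrho$.

Suppose first that $\theta(p)=0$. By \eqref{van}, the connection on $K_X$ with local form $-\partial\log\varrho$ is holomorphic along both curves. It is invariant, and its two values agree on $H$. By Theorem \ref{ThC}, $g$ preserves a rational connection on $K_X$.

Suppose now that $\theta(p)\ne0$. By invariance, only its $dx\wedge d\bar y$ and $dy\wedge d\bar x$ terms survive, and $\alpha\bar\beta=1$. So $\theta$ is nondegenerate and defines an invariant pseudo-K\"ahler metric. Put
$$\Gamma^m_{ij}=\theta^{m\bar l}\,\partial_i\theta_{j\bar l},\qquad Q^{mn}_{ij}=\theta^{n\bar l}\,\bar\partial_l\Gamma^m_{ij}.$$
By the K\"ahler symmetries, $Q$ is a section of the holomorphic bundle $\mathrm{End}(S^2T_X)$. Since $|\alpha\beta|=1$, every invariant tensor of odd rank vanishes at $p$. Applying \eqref{van} to $\bar\partial Q$, we see that $Q$ is holomorphic along both curves. By invariance its characteristic polynomial is constant along them. Also $Q(p)$ is diagonal, because it commutes with an operator having the distinct eigenvalues $\alpha^2,\alpha\beta,\beta^2$.

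If $Q(p)$ is not scalar, it has a simple eigenvalue. Theorem \ref{ThC} applies to the corresponding eigenline in $S^2T_X$, and Lemma \ref{eigen}(4) gives an eigenform.

If $Q(p)=2s\cdot\mathrm{id}$, then \eqref{van} gives $Q=2s\cdot\mathrm{id}$ along both curves. That is,
$$\bar\partial_l\Gamma^m_{ij}=s\,(\delta^m_i\theta_{j\bar l}+\delta^m_j\theta_{i\bar l}).$$
A projective connection is a torsion-free connection modulo terms $\delta^m_i\psi_j+\delta^m_j\psi_i$. So the projective class of $\Gamma$ is holomorphic along both curves. By Theorem \ref{ThC}, $g$ preserves a rational projective connection. \qed
\end{setup}

\section{Rational surfaces; proofs of Theorems \ref{ThA} and \ref{ThB}}

We first describe $X\setminus D$ when there is no eigenform.

\begin{lemma}\label{open}
Suppose that $X$ is rational and $g$ has no eigenform. Put $X^0=X\setminus D$. Then we have:
\begin{itemize}
\item[(1)] $X^0$ contains a smooth complete curve $C$ with $K_X.C>0$.
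\item[(2)] $\pi_1(X^0)$ is finite.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z\ge0$ be supported on $D$, and $m\ge1$. A member of $|mK_X+Z|$ would have $L$-degree zero, so it would be supported on $D$. Hence $|mK_X+Z|=\emptyset$ by Lemma \ref{eigen}(2).

(1) For $Z>0$, Riemann--Roch gives $p_a(Z)=\chi(K_X+Z)\le h^0(K_X+Z)=0$. By Artin's criterion \cite[Theorem 2.3]{Ar}, $D$ contracts to rational singularities on a normal projective surface $X'$, which is therefore $\Q$-factorial. The class $L$ descends to $X'$, and it is ample there by the Nakai--Moishezon criterion for $\R$-divisors.

Intersection with $K_X$ vanishes at $L$. It does not vanish on all of $N^1(X')$, since $K_X$ is not in the span of the components of $D$. So it is positive on some very ample class of $X'$. Take a general member of that class.

(2) The logarithmic plurigenera of $X^0$ vanish, since $|m(K_X+D)|=\emptyset$ for all $m\ge1$. By Keel and McKernan \cite[Theorem 1.1]{KM}, a smooth quasi-projective surface with this property is dominated by images of $\A^1$. So there is a dominant morphism $\psi:B\times\A^1\to X^0$ with $B$ a smooth curve.

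Let $C_0$ be the closure in $X^0$ of the image of a general fibre. Its normalization is $\A^1$ or $\P^1$. Its iterates have unbounded degree, whereas the images of the fibres have bounded degree. Since $\psi$ is dominant, some $g^nC_0$ is therefore dominated by a curve $B'\subset B\times\A^1$ which also dominates $B$. Replace $B'$ by its normalization. Both maps
$$\pi_1(B')\to\pi_1(B\times\A^1)\to\pi_1(X^0)$$
have image of finite index. Their composite is trivial, because it factors through the normalization of $g^nC_0$.
\end{proof}

\begin{proposition}\label{final}
If $X$ is rational and the hypothesis of Theorem $\ref{conn}$ holds, then $g$ has an eigenform.
\end{proposition}

\begin{proof}
Suppose not, and take $C$ as in Lemma \ref{open}. By Theorem \ref{conn}, $g$ preserves a rational connection on $K_X$ or a rational projective connection. Its polar curve is invariant, so it is holomorphic on $X^0$. In the first case $K_X.C=0$, a contradiction.

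In the second case consider the Liouville tensor. It is a natural section of $\Omega^1_X\otimes K_X$ which vanishes exactly when the connection is locally isomorphic to that of $\P^2$; see \cite{Car}. If it were nonzero, its kernel would be an invariant rational line field, contrary to Lemma \ref{eigen}(4). So there is a developing map $\tilde X^0\to\P^2$ from the universal cover, and it is a local biholomorphism. The canonical bundle of $\tilde X^0$ is thus negative on every compact curve. But the cover is finite, so the preimage of $C$ is compact, and it has positive canonical degree. This is a contradiction.
\end{proof}

\begin{setup}{\bf Proof of Theorem \ref{ThA}.}
Lemma \ref{eigen} gives (1) $\Leftrightarrow$ (2) $\Rightarrow$ (3), and (3) $\Rightarrow$ (4) is clear. Assume (4). Conditions (2) and (4) are unchanged by iteration, so we may make Assumption \ref{ass}. If two cycles of a horseshoe gave different elements of $\JJ(g)$, then cycles shadowing them in varying proportions would give a dense subset of the interval between these elements. So all cycles of all horseshoes give the same value as $p$. Proposition \ref{final} now gives (2). \qed
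\end{setup}

\begin{setup}{\bf Proof of Theorem \ref{ThB}.}
In case (1), $|\det D_xg^n|=1$ at every periodic point off $D$. The result follows from Theorem \ref{ThA} and Lemma \ref{eigen}(3).

In case (2), make Assumption \ref{ass}. It suffices to verify the hypothesis of Theorem \ref{conn} with $c=1$. Write the measure as $\nu=e^{-f}\vol$, and put $g^*\vol=e^\varphi\vol$. Then $f\circ g-f=\varphi$ holds $\nu$-almost everywhere. By Ruelle's inequality, after restricting $\nu$ to an invariant set we may assume that it has one positive and one negative exponent.

\smallskip
\emph{Step 1: for $\nu$-almost every $x$, the curve $W^u(x)$ meets $W^s(p)$ transversally, and $W^s(x)$ meets $W^u(p)$ transversally.} We argue as in \cite[\S 9]{BLS1}, using two facts found in \cite{Ca2} and \cite{CDp}. The first, due to Dinh and Sibony, is that a non-constant entire curve on which the slices of $T^+$ and $T^-$ both vanish lies in $D$. The second concerns a holomorphic disc $\Delta$ with a cut-off function $\chi$. The currents $\lambda^{-n}g^n_*(\chi[\Delta])$ converge to $(\int\chi\,T^+\wedge[\Delta])\,T^-$, and their images under $d$ and $dd^c$ tend to $0$ in mass.

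The manifold $W^u(x)$ is an entire curve not contained in $D$. The slice of $T^-$ on it vanishes, because its discs shrink under $g^{-n}$ while their slice masses are multiplied by $\lambda^n$. So $T^+\wedge[\Delta]\ne0$ for some disc $\Delta\subset W^u(x)$.

The current $S^+$ has a continuous potential, since $S^+\le T^+$, and $S^+\wedge T^-\ge\mu|_P\neq0$. So for large $n$, the disc $g^n\Delta$ has isolated intersections with a set of leaves of positive $m^s$-measure. By recurrence and \ref{box}(b), almost every leaf is a limit of horizontal graphs in $W^s(p)$ disjoint from it. These graphs meet $g^n\Delta$ transversally, by \cite[Lemma 6.4]{BLS1}. The other assertion is symmetric.

\smallskip
\emph{Step 2.} The conditional measures of $\nu$ on stable and unstable manifolds are equivalent to Lebesgue measure. This follows from the absolute continuity of the Pesin laminations and \cite[Corollary 6.1.4]{LY}. By Lusin's theorem and the ergodic theorem, there is an invariant set $G$ of full measure such that
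$$f(x')-f(x)=\sum_{n\ge1}\bigl(\varphi(g^{-n}x')-\varphi(g^{-n}x)\bigr)$$
whenever $x,x'\in G$ lie on one unstable manifold. The symmetric formula holds on stable manifolds.

Let $q=g^k(q)$ lie in a horseshoe. By the inclination lemma, Step 1 holds with $q$ in place of $p$. So there is a compact unstable disc $\Delta$ crossing $W^s(q)$ transversally, almost all of whose points are in $G$. The function $f$ is bounded on $\Delta\cap G$. Restricting to a Pesin set, we also find a compact continuous family $\mathcal F$ of stable discs with the following properties: they cross $W^u(q)$ transversally, their union has positive $\nu$-measure, and $f$ is uniformly bounded on their points in $G$.

For large $n$, the inclination lemma shows that $g^{kn}\Delta$ crosses all the discs of $\mathcal F$. By absolute continuity, it does so along a set of positive Lebesgue measure. Choose such an intersection point $g^{kn}z_n$ with $z_n\in\Delta\cap G$. The orbit segment from $z_n$ to $g^{kn}z_n$ stays near the cycle of $q$, except for a bounded number of steps, and the sum of its distances to that cycle is bounded. Therefore
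$$n\sum_{i=0}^{k-1}\varphi(g^iq)=\sum_{i=0}^{kn-1}\varphi(g^iz_n)+O(1)=f(g^{kn}z_n)-f(z_n)+O(1)=O(1).$$
So $|\det D_qg^k|=1$. Proposition \ref{final} and Lemma \ref{eigen} complete the proof. \qed
\end{setup}

Our proof uses the regularity of $g$ in Lemma \ref{tame}, and in confining poles and branch curves to $D$. We end by asking whether this is essential.

\begin{question}
Let $g$ be a birational self-map of $\P^2$ of dynamical degree $>1$. Suppose that $|\det D_xg^n|^{1/n}$ is constant on the saddle cycles which miss some curve. Does $g$ have an eigenform?
\end{question}

\end{document}
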